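\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\symbcl}{\Gamma_{\mathrm{cl}}}
\newcommand{\calccl}{\operatorname{Op}\Gamma_{\mathrm{cl}}}
\newcommand{\WFiso}{\operatorname{WF}_{\mathrm{iso}}}
\newcommand{\hamvf}{\mathsf{H}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Mk}{\mathcal{M}}
\newcommand{\meas}{\mathfrak{m}}
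\newcommand{\ang}[1]{\langle #1\rangle}

\title[Spectral rigidity and weak mixing]{Spectral rigidity and weak mixing for second order isotropic pseudodifferential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an elliptic isotropic operator of order $2$ with the same eigenvalues as a harmonic oscillator $H_\omega$. We ask whether $H$ has to propagate singularities as $H_\omega$ does. We prove that the spectrum determines $H_\omega$ locally, up to a quantized canonical transformation, if and only if the frequency vector $\omega$ is Diophantine (resonances are allowed). For a residual set of $\omega$ in every dimension $d\geq2$, and for every Liouville frequency ratio when $d=2$, the oscillator is a limit of isospectral operators whose Hamiltonian flows are weakly mixing. In this class of operators one can therefore hear neither integrability nor ergodicity.
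\end{abstract}

\maketitle

\section{Introduction}

Write $z=(x,\xi)\in\RR^{2d}$ and $I_j=(x_j^2+\xi_j^2)/2$. The harmonic oscillator with frequencies $\omega\in(0,\infty)^d$ is
\[
H_\omega=p_\omega^w(x,D),\qquad p_\omega=\omega\cdot I,
\]
where $w$ denotes Weyl quantization. Its eigenvalues are $\sum_j\omega_j(n_j+1/2)$, $n\in\NN_0^d$, and its classical flow is quasi-periodic with the same frequencies $\omega_j$. The recurrence of singularities under $e^{-itH_\omega}$ thus appears to be written in the spectrum. The purpose of this paper is to decide to what extent it really is.

Let $\symbcl^m$ be the Fréchet space of classical isotropic symbols $a\sim\sum_{j\ge0}a_{m-j}$, with $a_{m-j}$ homogeneous of degree $m-j$ in $z$. Let $\calccl^m$ be the space of their Weyl quantizations, with the same topology. We consider
\[
\mathcal E=\{H=p^w(x,D)\colon p\in\symbcl^2\text{ real},\ p_2>0\text{ on }\RR^{2d}\setminus0\}.
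\]
These operators are self-adjoint and have discrete spectrum. Doll~\cite{Doll} described the recurrence of singularities for them. It is governed by the Hamiltonian vector field $\hamvf_{p_2}=\pa_\xi p_2\,\pa_x-\pa_xp_2\,\pa_\xi$, which transports the isotropic wavefront set:
\begin{equation}\label{eq:prop}
\WFiso(e^{-itH}u)=\exp(t\hamvf_{p_2})\WFiso(u).
\end{equation}
By \emph{the flow of $H$} we mean $\exp(t\hamvf_{p_2})$ on $\{p_2=1\}$, with the Liouville measure.

Denote by $\Iso(\omega)\subset\mathcal E$ the set of operators that have the same eigenvalues as $H_\omega$, with the same multiplicities. Call a unitary operator $U$ \emph{canonical} if $A\mapsto U^*AU$ is a homeomorphism of every $\calccl^m$ and acts on principal symbols by $a_m\mapsto a_m\circ\kappa_U$, for a homogeneous symplectomorphism $\kappa_U$ of $\RR^{2d}\setminus0$. We say that $H$ and $U^*HU$ are \emph{equivalent}. Operators equivalent to $H_\omega$ are the trivial elements of $\Iso(\omega)$. Their flows are smoothly conjugate to that of $H_\omega$.

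We call $\omega$ \emph{Diophantine} if there are $\gamma>0$ and $\tau\in\NN_0$ with
\begin{equation}\label{eq:dio}
|\omega\cdot k|\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\ZZ^d\text{ such that }\omega\cdot k\ne0.
\end{equation}
This permits resonances. For instance, $\omega=(1,\dots,1)$ is Diophantine.

\begin{proposition}\label{prop:rigid}
If $\omega$ is Diophantine, then all elements of $\Iso(\omega)$ in some neighborhood of $H_\omega$ are equivalent to $H_\omega$.
\end{proposition}

A unit vector $v\in\omega^\perp$ is a \emph{Liouville direction} of $\omega$ if there are $k_n\in\ZZ^d$ with
\begin{equation}\label{eq:liou}
|k_n|\to\infty,\qquad k_n/|k_n|\to v,\qquad 0<|\omega\cdot k_n|\le|k_n|^{-n}.
\end{equation}
Such a direction exists exactly when $\omega$ is not Diophantine. We call $\omega$ \emph{fully Liouville} if $d\ge2$, the $\omega_j$ are rationally independent, and the Liouville directions span $\omega^\perp$. The last condition holds if $\omega_2/\omega_1,\dots,\omega_d/\omega_1$ are Liouville numbers. So for $d\ge2$ the fully Liouville vectors form a residual set.

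\begin{proposition}\label{prop:flex}
Let $\mathcal U$ be a neighborhood of $H_\omega$ in $\mathcal E$.
\begin{enumerate}[(i)]
\item If $\omega$ is not Diophantine, then there is $H\in\mathcal U\cap\Iso(\omega)$ whose flow is not topologically conjugate to the flow of any harmonic oscillator.
\item If $\omega$ is fully Liouville, then there is $H\in\mathcal U\cap\Iso(\omega)$ whose flow is weakly mixing.
\end{enumerate}
\end{proposition}

Together the two propositions give our main result.

\begin{theorem}\label{thm:main}
Among the operators in $\mathcal E$, the oscillator $H_\omega$ is locally determined by its spectrum, up to equivalence, if and only if $\omega$ is Diophantine. If $\omega$ is fully Liouville, then $H_\omega$ is a limit of operators which have exactly the same eigenvalues and whose flows are weakly mixing, in particular ergodic.
\end{theorem}

\begin{remark}
Under $H_\omega$ an isotropic singularity stays on the cone over a torus of dimension at most $d$. Under the operators of Proposition~\ref{prop:flex}(ii), by \eqref{eq:prop}, almost every isotropic singularity equidistributes in the $(2d-1)$-dimensional energy surface. The two propagators are nevertheless unitarily equivalent, so no statistic of the eigenvalues can tell them apart.
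\end{remark}

Proposition~\ref{prop:rigid} is local, and we do not know if $\Iso(\omega)$ is a single equivalence class for Diophantine $\omega$. The classical counterpart of this problem is Herman's question on Diophantine pseudo-rotations~\cite{Herman}. The operators in Proposition~\ref{prop:flex} are pseudodifferential, and we make no claim about Laplacians or potentials.

\subsection*{History}
Recurrence of singularities for perturbed oscillators goes back to Zelditch~\cite{Z83}. Doll, Gannot and Wunsch~\cite{DGW} and Doll and Zelditch~\cite{DZ} studied what the trace of the propagator retains of an isotropic perturbation of order one. For potentials, the inverse problem was treated by McKean and Trubowitz~\cite{MT} on the line and, semiclassically, by Guillemin, Uribe and Wang~\cite{GUW}. In these works the leading part of the operator is the oscillator. Here the principal symbol, and with it the flow, is the unknown.

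Whether isospectral operators must be conjugate by a Fourier integral operator, or have conjugate flows, is an old question; see Zelditch~\cite{Z92,Z04}. Trace invariants determine the Birkhoff normal form at suitable closed orbits (Guillemin~\cite{Gui}). Charles, Pelayo and V\~u Ng\d{o}c~\cite{CPV} recover a toric system from a semiclassical joint spectrum, which presupposes integrability. Schueth~\cite{Sch} found isospectral nilmanifolds of which only one has a completely integrable geodesic flow. We know of no earlier pair of isospectral elliptic operators, in dimension at least two, with one flow integrable and the other ergodic.

Several of our tools are borrowed. The proof of Proposition~\ref{prop:rigid} uses Weinstein's averaging method~\cite{Wei} and an iteration of Nash--Moser type~\cite{Ham}. It follows the principle, found in Rüssmann~\cite{Rus} and in Herman's last geometric theorem~\cite{FK}, that a Diophantine system without twist can be linearized. Arnaiz~\cite{Arn} has a related semiclassical result on the torus, in which the twist is removed by a counterterm. Our new ingredient is Proposition~\ref{prop:key}, which extracts the absence of twist from the spectrum.

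Ergodic homogeneous Hamiltonians near harmonic oscillators were constructed by Katok~\cite{Kat} with the method of Anosov and Katok~\cite{AK}. We use the Baire category form of that method, due to Fathi and Herman~\cite{FH}. From Fayad and Saprykina~\cite{FS} we take the quarter-turn conjugacies and the idea of reaching all Liouville numbers through polynomial bounds. What we add is that the construction can be carried out on operators, at fixed $\omega$, without moving any eigenvalue.

\subsection*{Outline}
Section~\ref{sec:calc} contains a quantitative Egorov theorem and the averaging formulas. In Section~\ref{sec:key} we show that the average of an isospectral perturbation is superlinearly small. Section~\ref{sec:dio} iterates this estimate and proves Proposition~\ref{prop:rigid}. Proposition~\ref{prop:flex} is proved in Section~\ref{sec:liou}, which depends only on Section~\ref{sec:calc}. The last section gives examples.

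\section{The isotropic calculus}\label{sec:calc}

\subsection{Symbols and norms}
Let $\BB$ be the radial compactification of $\RR^{2d}$, a closed ball with boundary defining function $\ang z^{-1}$. Then $a\in\symbcl^m$ if and only if $\ang z^{-m}a\in C^\infty(\BB)$, and the topology is given by the norms
\[
\|a^w\|_{m,r}=\|a\|_{m,r}=\|\ang z^{-m}a\|_{C^r(\BB)}.
\]
We abbreviate $\|\cdot\|_r=\|\cdot\|_{2,r}$. If $f$ is homogeneous on $\RR^{2d}\setminus0$, then $|f|_r$ is its $C^r$ norm on the unit sphere, and $\widehat f=(\chi f)^w$. Here $\chi$ is a fixed radial cutoff which vanishes near $0$ and equals $1$ near infinity. We put $\{a,b\}=\hamvf_ab$.

We use the following standard facts (cf.\ \cite{Hel,NR}).
\begin{enumerate}[(i)]
\item Composition $\calccl^m\times\calccl^{m'}\to\calccl^{m+m'}$ is continuous.
\item One has $i[a^w,b^w]=\{a,b\}^w+q(a,b)^w$, with a continuous bilinear map $q\colon\symbcl^m\times\symbcl^{m'}\to\symbcl^{m+m'-6}$. It vanishes if $a$ or $b$ is a quadratic polynomial.
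\item If $A\in\calccl^m$ and $s\in\RR$, then $H_\omega^{s-m/2}AH_\omega^{-s}$ is bounded on $L^2$ by a multiple of some $\|A\|_{m,r}$. For self-adjoint $A$ this gives $\pm A\le C\|A\|_{m,r}H_\omega^{m/2}$.
\item If $X\in\symbcl^2$ is real, then $X^w$ is essentially self-adjoint and $e^{-itX^w}$ preserves the Schwartz space.
\end{enumerate}
An operator is called \emph{smoothing} if its kernel is a Schwartz function.

\begin{lemma}\label{lem:closed}
The set $\Iso(\omega)$ is closed in $\mathcal E$.
\end{lemma}
\begin{proof}
If $H_n\to H$ in $\mathcal E$, then (iii) and ellipticity give $\pm(H_n-H)\le\epsilon_n(H+C)$ with $\epsilon_n\to0$. By the min-max principle, each eigenvalue converges.
\end{proof}

\subsection{Egorov's theorem}
Let $X(t)\in\symbcl^2$, $0\le t\le1$, be real and piecewise constant in $t$. Let $U(t,s)$ be the propagator of $i\pa_t-X(t)^w$ and $\kappa(t,s)$ the flow of $\hamvf_{X(t)}$. This vector field is smooth on $\BB$ and tangent to the boundary, so $\kappa(t,s)$ is a diffeomorphism of $\BB$. We need to know that the constants in Egorov's theorem are polynomial in the derivatives of this flow.

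\begin{lemma}\label{lem:egorov}
The operators $U(t,s)$ are canonical, and their symplectomorphisms are given by the flow of the part of $X(t)$ of degree two. For all $m,r$ there are $M,C$ with the following property. If $K\ge1$ bounds $\|X(t)\|_M$ and $\|\kappa(t,s)\|_{C^M(\BB)}$ for all $s,t$, then
\[
\|U(t,s)^*AU(t,s)\|_{m,r}\le CK^M\|A\|_{m,M}.
\]
\end{lemma}
\begin{proof}
Call a bound of this form polynomial. The function $\ang z/\ang{\kappa(t,s)z}$ is smooth on $\BB$ with polynomial bounds. So is its reciprocal, because $\kappa(t,s)^{-1}=\kappa(s,t)$. Hence pullback by $\kappa(t,s)$ acts on $\symbcl^m$ with polynomial bounds. For $A=a^w$ and fixed $t$ set
\[
b_0(s)=a\circ\kappa(t,s),\qquad b_{j+1}(s)=\int_s^tq(X(s'),b_j(s'))\circ\kappa(s',s)\,ds'.
\]
Then $b_j\in\symbcl^{m-4j}$, and $b=\sum_{j<N}b_j$ satisfies
\[
\pa_sb^w+i[X^w,b^w]=r_N^w,\qquad r_N=q(X,b_{N-1})\in\symbcl^{m-4N},
\]
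all with polynomial bounds. Integration gives
\begin{equation}\label{eq:duhamel}
U(t,s)^*AU(t,s)=b(s)^w+\int_s^tU(s',s)^*r_N(s')^wU(s',s)\,ds'.
\end{equation}

Take first $A=H_\omega^{2l}$ and $N=l$. The integral is then polynomially bounded on $L^2$. Therefore $H_\omega^lU(t,s)H_\omega^{-l}$ is polynomially bounded, and so is $H_\omega^{-l}U(t,s)H_\omega^l$ by duality. Now let $A$ be arbitrary and let $R$ be the integral in \eqref{eq:duhamel}. For given $l$ and large $N$, the operator $H_\omega^lRH_\omega^l$ is polynomially bounded. For large $l$ this controls any prescribed Schwartz seminorm of the Weyl symbol of $R$, and in particular $\|R\|_{m,r}$. This proves the estimate. The principal symbol is that of $b_0$.
\end{proof}

\begin{corollary}\label{cor:products}
Let $X_j\in\symbcl^2$ be real and $U_n=e^{-iX_1^w}\cdots e^{-iX_n^w}$.
\begin{enumerate}[(i)]
\item For all $m,r$ there are $M,C$, independent of $n$, such that $s=\sum_{j\le n}\|X_j\|_M\le1$ implies
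\[
\|U_n^*AU_n-A\|_{m,r}+\|U_nAU_n^*-A\|_{m,r}\le Cs\|A\|_{m,M}.
\]
\item If $\sum_j\|X_j\|_r<\infty$ for every $r$, then $U_n$ converges strongly to a canonical operator $U$, and $U_n^*AU_n\to U^*AU$ in $\calccl^m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Run the generator $X_j/\|X_j\|_M$ for time $\|X_j\|_M$. This represents $U_n$, and likewise $U_n^*$, as $U(s,0)$ for a family with $\|X(t)\|_M\le1$. Its flow is bounded in $C^{M-1}(\BB)$. Now (i) follows by applying Lemma~\ref{lem:egorov} to $\pa_t(U^*AU)=U^*i[X^w,A]U$.

For (ii), split off finitely many factors and use (i). This shows that conjugation by $U_n$ and by $U_n^*$ is equicontinuous on $\calccl^m$. Using (i) for a single factor, the differences of consecutive terms of $U_n^*AU_n$ and of $U_nAU_n^*$ are summable in every norm. For a Schwartz function $u$, the norms $\|H_\omega U_n^*u\|$ are bounded, so the differences of consecutive terms of $U_nu$ and $U_n^*u$ are summable in $L^2$. Hence the limit $U$ is unitary. The maps $\kappa_{U_n}$ and their inverses converge in $C^\infty$ by Gronwall's inequality.
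\end{proof}

\subsection{Averaging}
The rotations $R_\theta=\exp\hamvf_{\theta\cdot I}$, $\theta\in\TT^d=(\RR/2\pi\ZZ)^d$, act smoothly on $\BB$. Expand a symbol as $a=\sum_{k\in\ZZ^d}a^{(k)}$ with $a^{(k)}\circ R_\theta=e^{ik\cdot\theta}a^{(k)}$. Integration by parts gives $\|a^{(k)}\|_{m,r}\lesssim\ang k^{-l}\|a\|_{m,r+l}$. Assume \eqref{eq:dio} and set
\[
\Pi a=\sum_{\omega\cdot k=0}a^{(k)},\qquad Sa=\sum_{\omega\cdot k\ne0}\frac{a^{(k)}}{i\,\omega\cdot k},\qquad L=\tau+d+1.
\]
Both maps preserve real symbols, and $\Pi$ is the average over a closed subgroup of $\TT^d$. We have
\[
\{p_\omega,Sa\}=a-\Pi a,\qquad\|\Pi a\|_{m,r}\lesssim\|a\|_{m,r},\qquad\|Sa\|_{m,r}\lesssim\|a\|_{m,r+L}.
\]
The same holds for homogeneous functions and the norms $|\cdot|_r$. We let $\Pi$ and $S$ act on operators through their symbols. By fact (ii), $\Pi A$ commutes with $H_\omega$.

For self-adjoint $A\in\calccl^2$, any $D\in\calccl^2$ and $Y=SA$,
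\begin{equation}\label{eq:step}
\begin{aligned}
e^{iY}(H_\omega+D+A)e^{-iY}&=H_\omega+D+\Pi A\\
&\quad+\int_0^1e^{isY}\,i[Y,D+sA+(1-s)\Pi A]\,e^{-isY}ds.
\end{aligned}
\end{equation}
To see this, differentiate $e^{isY}(H_\omega+D+sA+(1-s)\Pi A)e^{-isY}$ in $s$ and use $i[Y,H_\omega]=\Pi A-A$.

\section{The averaged perturbation}\label{sec:key}

In this section and the next, $\omega$ is Diophantine. A difference of eigenvalues $\mu,\mu'$ of $H_\omega$ has the form $\omega\cdot k$ with $|k|\lesssim\max(\mu,\mu')$. Hence there is $\gamma_0>0$ such that the intervals
\begin{equation}\label{eq:gaps}
[\mu-\gamma_0\mu^{-\tau},\mu+\gamma_0\mu^{-\tau}],\qquad\mu\in\operatorname{spec}H_\omega,
\end{equation}
are pairwise disjoint.

The term that \eqref{eq:step} cannot remove is the average. The spectrum controls it.

\begin{proposition}\label{prop:key}
There are $M\ge L+2$, $\delta_0>0$ and $C$ with the following property. Let $H\in\Iso(\omega)$ satisfy $\|H-H_\omega\|_M\le\delta_0$, and put $f=p_2-p_\omega$. Then
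\begin{equation}\label{eq:key}
|\Pi f|_0\le C|f|_M^{1+1/(2L)}.
\end{equation}
If $f=0$, then $H$ is equivalent to $H_\omega$.
\end{proposition}

Perturbation theory applies only at energies where the perturbation is smaller than the gaps \eqref{eq:gaps}, and initially we know this only in a bounded range. In that range isospectrality forces the averaged perturbation to be much smaller than the gaps. Because its symbol is classical, it is then still below the gaps at twice the energy. Repeating this, we reach energies at which the principal symbol can be read off.

\begin{proof}
Put $\delta=\|H-H_\omega\|_M$ and $\epsilon=|f|_M\lesssim\delta$. We write $O_m(s)$ for a self-adjoint operator in $\calccl^m$ with $\|\cdot\|_{m,r}\lesssim s$. Step 1 loses only finitely many derivatives, so $r$ can be given any prescribed value by choosing $M$ large. Steps 2 to 4 use one fixed $r$, and their constants do not depend on $H$ or on the small number $\delta_0$.

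\smallskip\noindent\emph{Step 1: Normal form.}
Write $H=H_\omega+\widehat f+A_0$ with $A_0=O_1(\delta)$, and ignore $\widehat f$ for the moment. Suppose that $D_j=\Pi D_j=O_1(\delta)$ and $A_j=O_{1-j}(\delta)$. By \eqref{eq:step} and Corollary~\ref{cor:products}, conjugation with the generator $SA_j$ turns $H_\omega+D_j+A_j$ into $H_\omega+D_{j+1}+A_{j+1}$, where $D_{j+1}=D_j+\Pi A_j$ and $A_{j+1}=O_{-j}(\delta)$. Starting from $D_0=0$, after $4L+1$ steps we have a canonical $V$ with
\[
V^*(H_\omega+A_0)V=H_\omega+D+O_{-4L}(\delta),\qquad D=\Pi D=O_1(\delta).
\]
The generators have order at most one, so $V^*\widehat fV=\widehat f+O_1(\epsilon)$. Apply \eqref{eq:step} once more, to $V^*HV$ with $A=\widehat f$ and $Y=S\widehat f=O_2(\epsilon)$. We find that $H$ is equivalent to
\begin{equation}\label{eq:nf}
H_\omega+F+E,\qquad F=\Pi\widehat f+D,\qquad E=O_2(\epsilon^2)+O_1(\epsilon)+O_{-4L}(\delta).
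\end{equation}
The operator $F=O_2(\delta)$ commutes with $H_\omega$ and has principal symbol $\Pi f$. Moreover
\[
\pm E\le e(H_\omega),\qquad e(\mu)=C\big(\epsilon^2\mu+\epsilon\mu^{1/2}+\delta\mu^{-2L}\big).
\]

\smallskip\noindent\emph{Step 2: Comparison of eigenvalues.}
Choose an orthonormal basis with $H_\omega u_i=\mu_iu_i$ and $Fu_i=\nu_iu_i$. For small $\delta_0$,
\begin{equation}\label{eq:crude}
|\nu_i|+e(\mu_i)\le C\delta\mu_i\le\mu_i/4.
\end{equation}
Consider the condition
\begin{equation}
|\nu_i|+e(\mu_i)\le\gamma_0\mu_i^{-\tau}\qquad\text{whenever }\mu_i\le2\lambda.\tag{$\mathrm C_\lambda$}
\end{equation}
We claim that it implies
\begin{equation}\label{eq:improved}
|\nu_i|\le e(\mu_i)\qquad\text{whenever }\mu_i\le\lambda.
\end{equation}
The operator \eqref{eq:nf} has the eigenvalues $\mu_i$. It lies between the operators $H_\omega+F\pm e(H_\omega)$, whose eigenvalues are $\mu_i^\pm=\mu_i+\nu_i\pm e(\mu_i)$. Fix a sign and an eigenvalue $\mu\le\lambda$. The numbers $\mu_i^\pm$ with $\mu_i=\mu$ lie above all those with $\mu_i<\mu$ and below all those with $\mu_i>\mu$. This follows from \eqref{eq:gaps} for $\mu_i\le2\lambda$ and from \eqref{eq:crude} for $\mu_i>2\lambda$. In increasing order they therefore occupy the same positions as $\mu$ does in the spectrum of $H_\omega$. The min-max principle gives $\mu_i^-\le\mu\le\mu_i^+$ whenever $\mu_i=\mu$, which is \eqref{eq:improved}.

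\smallskip\noindent\emph{Step 3: Extrapolation.}
Assume $(\mathrm C_\lambda)$ with $\lambda$ large. Let $\varphi_z$ be the normalized Gaussian coherent state centered at $z$. Translating it to the origin shows that
\begin{equation}\label{eq:coherent}
\|(H_\omega-p_\omega(z))^N\varphi_z\|\lesssim_N\ang z^N.
\end{equation}
Set
\[
Q(z)=\|F\varphi_z\|^2=\sum_i\nu_i^2|\ang{u_i,\varphi_z}|^2,
\]
and let $\lambda/4\le p_\omega(z)\le\lambda/2$. The terms with $\mu_i\in[\lambda/8,\lambda]$ contribute $O(e(\lambda)^2)$ by \eqref{eq:improved}. For the other terms $|\mu_i-p_\omega(z)|\gtrsim\lambda+\mu_i$, so they contribute $O(\delta^2\lambda^{-N})$ by \eqref{eq:crude} and \eqref{eq:coherent}. Thus $Q\lesssim e(\lambda)^2$ in this shell.

The function $Q$ is the convolution of the Weyl symbol of $F^2$ with a normalized Gaussian. By Taylor's formula,
\[
Q=\sum_{j=0}^{8L+3}Q_j+O(\delta^2|z|^{-8L}),\qquad Q_0=(\Pi f)^2,
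\]
with $Q_j$ homogeneous of degree $4-j$. The remainder is $O(e(\lambda)^2)$ for $|z|^2\gtrsim\lambda$. Restrict the sum to a ray $z=t\sqrt\lambda\,\zeta$ with $p_\omega(\zeta)=1$. It becomes a Laurent polynomial in $t$ of fixed degree, which is $O(e(\lambda)^2)$ for $1/4\le t^2\le1/2$. All norms on a finite dimensional space are equivalent, so $\lambda^{2-j/2}|Q_j|_0\lesssim e(\lambda)^2$ for each $j$. Consequently
\begin{equation}\label{eq:extra}
|\Pi f|_0\lesssim e(\lambda)/\lambda,\qquad Q\lesssim e(\lambda)^2\quad\text{on }\Omega=\{\lambda\le p_\omega\le8\lambda\}.
\end{equation}

Now let $2\lambda\le\mu_i\le4\lambda$. We have $\int|\ang{u_i,\varphi_z}|^2dz=(2\pi)^d$, and outside $\Omega$ the integrand is $O((\lambda+|z|^2)^{-N})$ by \eqref{eq:coherent}. The volume of $\Omega$ is $O(\lambda^d)$, so $|\ang{u_i,\varphi_z}|\gtrsim\lambda^{-d/2}$ for some $z\in\Omega$. Since $|\nu_i\ang{u_i,\varphi_z}|\le Q(z)^{1/2}$, we obtain
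\begin{equation}\label{eq:next}
|\nu_i|+e(\mu_i)\lesssim\lambda^{d/2}e(\lambda)\qquad\text{for }2\lambda\le\mu_i\le4\lambda.
\end{equation}

\smallskip\noindent\emph{Step 4: Induction on the energy.}
If $\lambda\le\epsilon^{-1/L}$, then $e(\lambda)\lesssim\lambda^{1/2-L}$, and the right side of \eqref{eq:next} is $O(\lambda^{-\tau-1})$. So there is a constant $\lambda_0$ such that
\[
(\mathrm C_\lambda)\Longrightarrow(\mathrm C_{2\lambda})\qquad\text{for }\lambda_0\le\lambda\le\epsilon^{-1/L}.
\]
Choose $\delta_0$ so small that $\lambda_0\le\epsilon^{-1/L}$ and that $(\mathrm C_{\lambda_0})$ follows from \eqref{eq:crude}. If $\epsilon>0$, we obtain $(\mathrm C_\lambda)$ for some $\lambda$ comparable to $\epsilon^{-1/L}$. Then \eqref{eq:extra} gives
\[
|\Pi f|_0\lesssim\epsilon^2+\epsilon\lambda^{-1/2}+\lambda^{-2L}\lesssim\epsilon^{1+1/(2L)}.
\]

\smallskip\noindent\emph{Step 5: The case $f=0$.}
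Now the induction never stops, and \eqref{eq:extra} shows that $Q=O(|z|^{-8L})$. The leading homogeneous term of $Q$ is the square of that of $F$, so $F$ has order $-4L$. Thus $H$ is equivalent to $H_\omega+A$ with $A\in\calccl^{-4L}$. From here on, constants may depend on $H$.

We continue to average. If $A=a^w$ and $a-\Pi a$ has order $-j$, we use the generator $X_j=\chi(z/\rho_j)Sa$, with $\rho_j$ so large that $\|X_j\|_j\le2^{-j}$. This is possible because $\ang z^{-2}Sa$ vanishes to order $j+2$ at $\pa\BB$. The cutoff affects \eqref{eq:step} only by smoothing terms, so the order of $A-\Pi A$ drops by at least one. By Corollary~\ref{cor:products}(ii) the product of these transformations converges. Hence $H$ is equivalent to $H_\omega+F+E$, where now $F=\Pi F\in\calccl^{-4L}$ and $E$ is smoothing.

Repeat Step 2 with $e(\mu)=C_N\mu^{-N}$, $N>\tau$. The inequalities $|\nu_i|+e(\mu_i)\le\gamma_0\mu_i^{-\tau}$ fail for only finitely many $i$, and these do not affect the ordering near large eigenvalues. So $\nu_i=O(\mu_i^{-\infty})$, that is, $F$ is smoothing. We may therefore assume that $H=H_\omega+R$ with $R$ smoothing.

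Let $P_\mu$ and $P'_\mu$ be the eigenprojections of $H_\omega$ and $H$. They have the same rank. From $(H-\mu)P_\mu=RP_\mu=O(\mu^{-\infty})$ and \eqref{eq:gaps} we get $(1-P_\mu')P_\mu=O(\mu^{-\infty})$. For large $\mu$ define $W$ on the range of $P_\mu$ as $P'_\mu(P_\mu P'_\mu P_\mu)^{-1/2}$. For the remaining $\mu$ let it be any isometry onto the range of $P'_\mu$. Then $W$ is unitary, $W^*HW=H_\omega$, and $(W-1)P_\mu=O(\mu^{-\infty})$. Ellipticity gives $H_\omega^l(W-1)P_\mu=O(\mu^l)$ for all $l$, and interpolation improves this to $O(\mu^{-\infty})$. Hence $W-1$ is smoothing and $W$ is canonical.
\end{proof}

\section{Diophantine frequencies}\label{sec:dio}

Only the principal symbol appears on the right of \eqref{eq:key}. We can therefore run the iteration on principal symbols, as long as the operators stay in a fixed neighborhood of $H_\omega$.

We recall three standard tools (cf.\ \cite{Ham}), stated for functions homogeneous of degree two. The first is interpolation: $|f|_r\lesssim|f|_0^{1-r/\ell}|f|_\ell^{r/\ell}$ for $r\le\ell$. The second is a family of real smoothing operators $T_K$, $K\ge1$, with
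\[
|T_Kf|_{r+s}\lesssim K^s|f|_r,\qquad|(1-T_K)f|_r\lesssim K^{-s}|f|_{r+s}\qquad(r,s\ge0).
\]
The third follows from the chain rule, interpolation and Gronwall's inequality. If $|X|_2\le1$, $|s|\le1$ and $r\ge1$, then
\begin{equation}\label{eq:tame}
|g\circ\exp(s\hamvf_X)|_0\lesssim|g|_0,\qquad|g\circ\exp(s\hamvf_X)|_r\lesssim|g|_r+|g|_1|X|_{r+1}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Take $M$ and $\delta_0$ from Proposition~\ref{prop:key}. Let $M'\ge M$ be the number of derivatives that Corollary~\ref{cor:products}(i) requires for the norm $\|\cdot\|_M$. Put
\[
c=\frac1{2L},\qquad b=\frac c{8(L+1)},
\]
and fix $\ell$ so large that
\[
\ell\ge4(M'+L),\qquad b\ell\ge3,\qquad(1-2M/\ell)(1+c)\ge1+c/2.
\]
For a small $\eta_0>0$ let $\eta_{n+1}=\eta_n^{1+c/4}$ and $K_n=\eta_n^{-b}$.

Let $H^{(0)}\in\Iso(\omega)$ be such that $\|H^{(0)}-H_\omega\|_\ell$ is at most a small multiple of $\eta_0$. Given $H^{(n)}\in\Iso(\omega)$ with principal symbol $p_\omega+f_n$, define
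\[
X_n=ST_{K_n}f_n,\qquad H^{(n+1)}=e^{i\widehat X_n}H^{(n)}e^{-i\widehat X_n}.
\]
Then $p_\omega+f_{n+1}=(p_\omega+f_n)\circ\exp\hamvf_{X_n}$. We prove by induction that
\begin{equation}\label{eq:ind}
|f_n|_0\le\eta_n,\qquad1+|f_n|_\ell\le\eta_n^{-1}.
\end{equation}

This is true for $n=0$. Suppose that it holds up to $n$. Interpolation gives $|f_j|_r\lesssim\eta_j^{1-2r/\ell}$ for $j\le n$ and $r\le\ell$. Hence $|X_j|_{M'}\lesssim|f_j|_{M'+L}\lesssim\eta_j^{1/2}$. For small $\eta_0$, Corollary~\ref{cor:products}(i) shows that
\begin{equation}\label{eq:stay}
\|H^{(n)}-H_\omega\|_M\le C\eta_0^{1/2}\le\delta_0,
\end{equation}
so Proposition~\ref{prop:key} applies to $H^{(n)}$.

Put $a=T_{K_n}f_n$ and $a'=f_n-a$. On principal symbols, \eqref{eq:step} reads
\[
f_{n+1}=\Pi f_n+a'-\Pi a'+\int_0^1\{X_n,a'+sa+(1-s)\Pi a\}\circ\exp(s\hamvf_{X_n})\,ds.
\]
Therefore
\[
|f_{n+1}|_0\lesssim|f_n|_M^{1+c}+K_n^{-\ell}|f_n|_\ell+|f_n|_M^2\lesssim\eta_n^{1+c/2}.
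\]
Since $|X_n|_{r+1}\lesssim K_n^{L+1}|f_n|_r$, the estimate \eqref{eq:tame} also gives, for every $r\ge1$,
\begin{equation}\label{eq:high}
1+|f_{n+1}|_r\le C_r\eta_n^{-c/8}(1+|f_n|_r).
\end{equation}
For small $\eta_0$ the last two inequalities imply \eqref{eq:ind} at $n+1$.

By \eqref{eq:high}, consecutive terms of the sequence $\eta_n(1+|f_n|_r)$ have ratio at most $C_r\eta_n^{c/8}\to0$. So $|f_n|_r\lesssim_r\eta_n^{-1}$ for all $r$. Interpolating between $0$ and $4r$ yields $|f_n|_r\lesssim_r\eta_n^{1/2}$, and hence $\sum_n\|\widehat X_n\|_r<\infty$ for all $r$. By Corollary~\ref{cor:products}(ii), the operators $H^{(n)}$ converge to an operator equivalent to $H^{(0)}$. The limit has principal symbol $p_\omega$ and satisfies \eqref{eq:stay}. By the last assertion of Proposition~\ref{prop:key} it is equivalent to $H_\omega$.
\end{proof}

\section{Liouville frequencies}\label{sec:liou}

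Let $\mathcal G$ be the group of canonical operators. For $U\in\mathcal G$ with $\kappa=\kappa_U$, the operator $UH_\omega U^*\in\Iso(\omega)$ has principal symbol $p_\omega\circ\kappa^{-1}$ and flow $\kappa R_{t\omega}\kappa^{-1}$. If $X$ is real and homogeneous of degree two, replacing $U$ by $Ue^{-i\widehat X}$ replaces $\kappa$ by $\kappa\circ\exp\hamvf_X$. We will change $\kappa$ substantially in this way while hardly changing the operator.

\subsection{Almost commuting transformations}
Where all $I_j$ are positive, define angles by $x_j=\sqrt{2I_j}\sin\theta_j$ and $\xi_j=\sqrt{2I_j}\cos\theta_j$. Hamilton's equations become $\dot\theta=\pa_IX$, $\dot I=-\pa_\theta X$. Let
\[
\Sigma=\{I\in(0,\infty)^d\colon\omega\cdot I=1\},
\]
with normalized Lebesgue measure. Given a real $g\in C_c^\infty(\Sigma\times\TT)$, extend $g(I,\phi)$ to be homogeneous of degree one in $I$. Let $v$ be a Liouville direction and let $k$ run through a sequence as in \eqref{eq:liou}. Define
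\[
X_k=|k|^{-1}g(I,k\cdot\theta),\qquad h_k=\exp\hamvf_{X_k}.
\]
The system
\begin{equation}\label{eq:reduced}
\dot I=-v\,\pa_\phi g,\qquad\dot\phi=v\cdot\pa_Ig
\end{equation}
preserves $\Sigma\times\TT$ and its measure. Let $J(I,\phi)$ be the first component of its time one map.

\begin{lemma}\label{lem:almost}
Along the sequence, $e^{-i\widehat X_k}H_\omega e^{i\widehat X_k}\to H_\omega$ in $\calccl^2$. Moreover, uniformly on $\Sigma\times\TT^d$,
\begin{equation}\label{eq:hk}
h_k(I,\theta)=(J(I,k\cdot\theta),\theta)+o(1).
\end{equation}
\end{lemma}
\begin{proof}
With $\phi=k\cdot\theta$, the equations of motion of $X_k$ consist of \eqref{eq:reduced} with $k/|k|$ in place of $v$, together with $\dot\theta=|k|^{-1}\pa_Ig$. This gives \eqref{eq:hk}.

The cutoff $\chi$ is a function of $I$, so the flow of $\chi X_k$ has the same description with $\chi g$ in place of $g$. In the variables $(\ang z^{-1},I/|z|^2,\phi,\theta)$, which are valid up to $\pa\BB$, this system is bounded in $C^\infty$ uniformly in $k$. Its support is compact and stays away from the sets $I_j=0$. Large derivatives come only from the substitution $\phi=k\cdot\theta$ in the initial data. So for times $|s|\le1$ the flow is $O(|k|^r)$ in $C^r(\BB)$. We also have
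\[
\|\widehat X_k\|_r\lesssim|k|^r,\qquad\{p_\omega,\chi X_k\}=\frac{\omega\cdot k}{|k|}\,\chi\,\pa_\phi g(I,k\cdot\theta).
\]
Since $p_\omega$ is quadratic,
\[
e^{-i\widehat X_k}H_\omega e^{i\widehat X_k}-H_\omega=\int_0^1e^{-is\widehat X_k}\{p_\omega,\chi X_k\}^we^{is\widehat X_k}\,ds.
\]
By Lemma~\ref{lem:egorov}, the norm $\|\cdot\|_r$ of the right side is $O(|\omega\cdot k|\,|k|^{C_r})$. This tends to zero by \eqref{eq:liou}.
\end{proof}

Conjugation by a fixed $U\in\mathcal G$ is continuous. Thus for large $k$, passing from $\kappa$ to $\kappa\circ h_k$ changes $UH_\omega U^*$ as little as we wish.

\subsection{A proximal pair}
\begin{proof}[Proof of Proposition~\ref{prop:flex}(i)]
Let $v$ be a Liouville direction. Choose $I'\in\Sigma$ and $l>0$ with $I''=I'+lv\in\Sigma$. Let $z',z''$ be the points with these actions and $\theta=0$. Let $\mathcal O'$ be the closure in $\mathcal E$ of the set of all $UH_\omega U^*$ such that $\kappa_U$ fixes $z'$ and $z''$. It is a Baire space containing $H_\omega$, and $\mathcal O'\subset\Iso(\omega)$ by Lemma~\ref{lem:closed}. For $\eta>0$ the condition
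\begin{equation}\label{eq:proximal}
\inf_{t\in\RR}|\exp(t\hamvf_{p_2})z'-\exp(t\hamvf_{p_2})z''|<\eta
\end{equation}
defines an open subset of $\mathcal O'$. We show that it is dense.

Start from $U$ such that $\kappa=\kappa_U$ fixes both points. Take $g=N\beta(I)\sigma(\phi)$, where $\beta(I'+sv)=s$ for $0\le s\le l$, and where $\sigma=0$ near $0$ and $\sigma=\phi-\pi$ near $\pi$. Then $h_k$ fixes $z'$ and $z''$. The set $\phi=\pi$ is invariant under \eqref{eq:reduced}, and
\[
J(I',\pi)=I',\qquad J(I'',\pi)=I'+e^{-N}lv.
\]
At time $t=\pi/(\omega\cdot k)$ the points $R_{t\omega}z'$ and $R_{t\omega}z''$ have the same angle $\theta$, and $k\cdot\theta=\pi$. By \eqref{eq:hk},
\[
|\kappa h_kR_{t\omega}z'-\kappa h_kR_{t\omega}z''|\le C_\kappa e^{-N}+o(1).
\]
Choosing first $N$ and then $k$ large, we obtain \eqref{eq:proximal} for an element of $\mathcal O'$ arbitrarily close to $UH_\omega U^*$.

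By Baire's theorem the infimum in \eqref{eq:proximal} is zero on a dense subset of $\mathcal O'$. For these operators, two distinct points of the compact energy surface come arbitrarily close to each other under the flow. This property is invariant under topological conjugacy. The flow of an oscillator consists of isometries and does not have it.
\end{proof}

\subsection{Weak mixing}
Assume that $\omega$ is fully Liouville. We identify functions on an energy surface with functions on $\RR^{2d}\setminus0$ that are homogeneous of degree zero. The Liouville measure $\meas$ then corresponds to the normalization of $e^{-p_2}dz$. For $p_\omega$ it is the product measure on $\Sigma\times\TT^d$.

For a continuous $u$ of degree zero write $u\sim\sum_{m\in\ZZ^d}u_m(I)e^{im\cdot\theta}$ and set
\[
\Phi(u)=\sup_m\|u_m\|,
\]
where $\|\cdot\|$ is now the norm of $L^2(\Sigma)$. To $v$ and $g$ we associate the operators
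\[
\Mk^j\psi(I)=\frac1{2\pi}\int_0^{2\pi}\psi(J(I,\phi))e^{-ij\phi}\,d\phi,\qquad j\in\ZZ.
\]
They are contractions of $L^2(\Sigma)$, because \eqref{eq:reduced} preserves measure.

\begin{lemma}\label{lem:modes}
Along the sequence of vectors $k$,
\[
\|(u\circ h_k)_0-\Mk^0u_0\|\to0,\qquad\limsup\Phi(u\circ h_k)\le\sup_{m,j}\|\Mk^ju_m\|.
\]
\end{lemma}
\begin{proof}
The Fejér means of $u$ converge uniformly, leave $u_0$ unchanged, and multiply each $u_m$ by a number in $[0,1]$. So we may assume that only finitely many $u_m$ are nonzero. By \eqref{eq:hk}, up to a uniform error $o(1)$ the function $u\circ h_k$ equals
\[
\sum_mu_m(J(I,k\cdot\theta))e^{im\cdot\theta}=\sum_{m,j}\Mk^ju_m(I)\,e^{i(m+jk)\cdot\theta}.
\]
For large $|k|$ the frequencies $m+jk$ are pairwise distinct, and $m+jk=0$ only for $m=0$, $j=0$.
\end{proof}

A \emph{cylinder} in the direction $v$ is a set $Z=\{y+slv\colon y\in Z',\ 0<s<1\}$ with closure in $\Sigma$. Here $l>0$, and $Z'$ is an open cube of dimension $d-2$ orthogonal to $v$ (a point if $d=2$).

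\begin{lemma}\label{lem:turn}
For every cylinder $Z$ there is $g\in C_c^\infty(Z\times\TT)$ such that
\[
J(y+slv,2\pi t)=y+tlv\qquad(y\in Z',\ 0<s,t<1)
\]
outside a subset of $Z\times\TT$ of arbitrarily small measure.
\end{lemma}
\begin{proof}
The system \eqref{eq:reduced} conserves $y$. For fixed $y$ it is a Hamiltonian system in the unit square of the variables $(s,t)$, with Hamiltonian a constant multiple of $g$. Let $\alpha(s,t)$ be the area enclosed by the level curve of $(s-\frac12)^{2N}+(t-\frac12)^{2N}$ through $(s,t)$. Away from the center $\alpha$ is smooth and its flow has period one. By fourfold symmetry, the time one map of $\pm\alpha/4$, for the right sign, is the quarter turn $(s,t)\mapsto(t,1-s)$. Multiply this Hamiltonian by a function of $\alpha$ which vanishes near the center and near the boundary of the square, and by a cutoff in $y$. For large $N$ both factors can be taken equal to one outside a set of small measure.
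\end{proof}

\begin{lemma}\label{lem:spread}
Let $U\in\mathcal G$, let $u$ be continuous of degree zero, and assume that $u\circ\kappa_U$ has mean zero on $\Sigma\times\TT^d$. Then there are $U'\in\mathcal G$ with $U'H_\omega U'^*$ arbitrarily close to $UH_\omega U^*$ and $\Phi(u\circ\kappa_{U'})$ arbitrarily small.
\end{lemma}
\begin{proof}
Let $\eta>0$. We may assume $|u|\le1$.

We first treat the mode $m=0$. Let $\mathcal S$ be the strong closure of the set of finite products of operators $\Mk^0$, over all $v$ and $g$. It is a semigroup of contractions. By Lemma~\ref{lem:turn} it contains, for each cylinder $Z$, the orthogonal projection $E_Z$ which averages over the segments $y=\mathrm{const}$ in $Z$ and is the identity outside $Z$. By von Neumann's theorem on alternating projections, $\mathcal S$ contains the projection onto any finite intersection of ranges of such $E_Z$. Passing to a decreasing limit, the same holds for countable intersections.

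Choose Liouville directions spanning $\omega^\perp$, and for each of them countably many cylinders covering $\Sigma$. A function in all the corresponding ranges has zero distributional gradient, so it is constant. Hence $\mathcal S$ contains the projection onto the constants. Some finite product of operators $\Mk^0$ therefore maps $(u\circ\kappa_U)_0$ to a function of norm less than $\eta$. We realize its factors one after another by Lemmas~\ref{lem:almost} and~\ref{lem:modes}. After an arbitrarily small change of $UH_\omega U^*$, we may thus assume that $w=u\circ\kappa_U$ satisfies $\|w_0\|<\eta$.

Next we spread out the other modes. Fix a Liouville direction $v$ and let $G=(v\cdot I)^2/(\omega\cdot I)$. The operator $\widehat G$ commutes with $H_\omega$, so replacing $U$ by $Ue^{-iN\widehat G}$ does not change $UH_\omega U^*$ at all. It replaces $w_m$ by $e^{iNm\cdot\nabla G}w_m$, and on $\Sigma$
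\begin{equation}\label{eq:quadratic}
m\cdot\nabla G=-(m\cdot\omega)(v\cdot I)^2+2(m\cdot v)(v\cdot I).
\end{equation}
Choose finitely many disjoint cylinders in the direction $v$ which cover $\Sigma$ up to measure $\eta^2$. Let $g$ be the sum of the corresponding functions from Lemma~\ref{lem:turn}, with exceptional sets of total measure at most $\eta^2$. If $|\psi|\le1$, then $\Mk^j\psi$ differs by $O(\eta)$ in $L^2$, uniformly in $j$, from the function that vanishes outside the cylinders and equals
\begin{equation}\label{eq:chord}
\int_0^1\psi(y+tlv)e^{-2\pi ijt}\,dt
\end{equation}
on each of them.

Take $\psi=e^{iNm\cdot\nabla G}w_m$. If $\|w_m\|\le\eta$, then $\|\Mk^j\psi\|\le\eta$. This leaves finitely many $m$, all nonzero, and for them $m\cdot\omega\ne0$. By \eqref{eq:quadratic}, the phase in \eqref{eq:chord} is a quadratic polynomial in $t$ whose leading coefficient is a nonzero multiple of $N$. Its exponential has integral $O(N^{-1/2})$ over every interval, uniformly in $j$ and $y$. Since $w_m$ is uniformly continuous on the cylinders, \eqref{eq:chord} tends to zero as $N\to\infty$, uniformly in $j$ and $y$. So for large $N$,
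\[
\sup_{m,j}\|\Mk^j(e^{iNm\cdot\nabla G}w_m)\|\lesssim\eta.
\]
By Lemmas~\ref{lem:almost} and~\ref{lem:modes} we can take $U'=Ue^{-iN\widehat G}e^{-i\widehat X_k}$ with $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flex}(ii)]
Let $\mathcal O\subset\Iso(\omega)$ be the closure of $\{UH_\omega U^*\colon U\in\mathcal G\}$ in $\mathcal E$. For $H\in\mathcal O$ with Liouville measure $\meas$ put
\[
\mathcal W(u,H)=\inf_{t\in\RR}\bigg|\int(u\circ\exp t\hamvf_{p_2})\,\bar u\,d\meas-\Big|\int u\,d\meas\Big|^2\bigg|.
\]
For continuous $u$ this is upper semicontinuous in $H$. It does not change when a constant is added to $u$.

Let $H=UH_\omega U^*$, and let $w$ be $u\circ\kappa_U$ minus its mean. The expression inside the outer absolute value is $\sum_m\|w_m\|^2e^{it\omega\cdot m}$. The numbers $\omega\cdot m$ are distinct, so its mean square over $t\in\RR$ is $\sum_m\|w_m\|^4$. Hence
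\[
\mathcal W(u,UH_\omega U^*)\le\Phi(u\circ\kappa_U)\sup|u|.
\]
By Lemma~\ref{lem:spread}, the open sets $\{H\in\mathcal O\colon\mathcal W(u,H)<\eta\}$ are dense.

Let $u$ run through a countable dense subset of $C(\Sph^{2d-1})$. By Baire's theorem there is a dense set of $H\in\mathcal O$ with $\mathcal W(u,H)=0$ for all these $u$, and then by continuity for all $u\in L^2(\meas)$. If $u$ is an eigenfunction of the flow with mean zero, then $\mathcal W(u,H)=\int|u|^2d\meas$, so $u=0$. Thus the only eigenfunctions are the constants, and the flow is weakly mixing. Since $H_\omega\in\mathcal O$, such operators exist in $\mathcal U$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Isotropic and algebraic frequencies}
The vector $\omega=(1,\dots,1)$ satisfies \eqref{eq:dio} with $\tau=0$. So an operator in $\mathcal E$ that is close to $\frac12(\Delta+|x|^2)$, with $\Delta\ge0$, and has the same eigenvalues is equivalent to it. Proposition~\ref{prop:rigid} also applies to almost every $\omega$. By Liouville's inequality it applies to every $\omega$ with algebraic entries, whatever its resonances.

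\subsection{Anisotropic oscillators in the plane}
Let $d=2$ and $\omega=(1,\beta)$. If $\beta$ is a Liouville number, then $\omega$ is fully Liouville. Otherwise it is Diophantine. So exactly one of the following holds:
\begin{itemize}
\item $\beta$ is not a Liouville number, and every isospectral operator near $H_\omega$ is equivalent to $H_\omega$;
\item $\beta$ is a Liouville number, and $H_\omega$ is a limit of isospectral operators with weakly mixing flows.
\end{itemize}
For example, take $\beta=\sum_{n\ge1}2^{-n!}$. The numbers $(n_1+\frac12)+\beta(n_2+\frac12)$, $n\in\NN_0^2$, are then the complete list of eigenvalues of an elliptic operator with ergodic flow.

\subsection{Recurrence that is invisible in the trace}
Section~\ref{sec:key} works with individual eigenvalues and not with the singularities of $\operatorname{Tr}e^{-itH}$. The following example shows that those singularities can miss the recurrence completely.

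For $d=2$ let $N_j=I_j^w-\frac12$ and $N=N_1+N_2$. Cantor's pairing polynomial is a bijection $\NN_0^2\to\NN_0$, so $\frac12N(N+1)+N_1$ has the simple eigenvalues $0,1,2,\dots$. By the theorem on powers of positive elliptic operators (cf.\ \cite{Hel}),
\[
H=\big(N(N+1)+2N_1+1\big)^{1/2}
\]
lies in $\mathcal E$ and has principal symbol $I_1+I_2$. By \eqref{eq:prop}, every isotropic singularity recurs at time $2\pi$.

The eigenvalues of $H$ are $\sqrt{2n+1}$, $n\in\NN_0$. For $\psi\in C_c^\infty(0,\infty)$, Poisson summation gives
\[
\operatorname{Tr}\psi(H/\lambda)e^{-itH}=\lambda^2\sum_{l\in\ZZ}(-1)^l\int\psi(y)\,e^{i(\pi l\lambda^2y^2-t\lambda y)}\,y\,dy.
\]
For $t$ in a compact subset of $\RR\setminus0$ and large $\lambda$, none of the phases is stationary. The sum and all its $t$-derivatives are therefore $O(\lambda^{-\infty})$. Summing over a dyadic partition of unity shows that $\operatorname{Tr}e^{-itH}$ is smooth on $\RR\setminus0$.

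\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970).

\bibitem{Arn} V. Arnaiz, \emph{Spectral stability and semiclassical measures for renormalized KAM systems}, Nonlinearity \textbf{33} (2020).

\bibitem{CPV} L. Charles, \'A. Pelayo and S. V\~u Ng\d{o}c, \emph{Isospectrality for quantum toric integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem{Doll} M. Doll, \emph{Recurrence of singularities for second order isotropic pseudodifferential operators}, arXiv preprint (2017).

\bibitem{DGW} M. Doll, O. Gannot and J. Wunsch, \emph{Refined Weyl law for homogeneous perturbations of the harmonic oscillator}, Comm. Math. Phys. \textbf{362} (2018).

\bibitem{DZ} M. Doll and S. Zelditch, \emph{Schr\"odinger trace invariants for homogeneous perturbations of the harmonic oscillator}, arXiv:1811.06946.

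\bibitem{FH} A. Fathi and M. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque \textbf{49} (1977).

\bibitem{FK} B. Fayad and R. Krikorian, \emph{Herman's last geometric theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{FS} B. Fayad and M. Saprykina, \emph{Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005).

\bibitem{Gui} V. Guillemin, \emph{Wave-trace invariants}, Duke Math. J. \textbf{83} (1996).

\bibitem{GUW} V. Guillemin, A. Uribe and Z. Wang, \emph{Band invariants for perturbations of the harmonic oscillator}, J. Funct. Anal. \textbf{263} (2012).

\bibitem{Ham} R.~S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982).

\bibitem{Hel} B. Helffer, \emph{Th\'eorie spectrale pour des op\'erateurs globalement elliptiques}, Ast\'erisque \textbf{112} (1984).

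\bibitem{Herman} M. Herman, \emph{Some open problems in dynamical systems}, Proceedings of the International Congress of Mathematicians, Vol.~II, Berlin, 1998.

\bibitem{Kat} A.~B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. \textbf{7} (1973).

\bibitem{MT} H.~P. McKean and E. Trubowitz, \emph{The spectral class of the quantum-mechanical harmonic oscillator}, Comm. Math. Phys. \textbf{82} (1982).

\bibitem{NR} F. Nicola and L. Rodino, \emph{Global pseudo-differential calculus on Euclidean spaces}, Birkh\"auser, 2010.

\bibitem{Rus} H. R\"ussmann, \emph{\"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. \textbf{169} (1967).

\bibitem{Sch} D. Schueth, \emph{Integrability of geodesic flows and isospectrality of Riemannian manifolds}, Math. Z. \textbf{260} (2008).

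\bibitem{Wei} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. \textbf{44} (1977).

\bibitem{Z83} S. Zelditch, \emph{Reconstruction of singularities for solutions of Schr\"odinger's equation}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem{Z92} S. Zelditch, \emph{Isospectrality in the FIO category}, J. Differential Geom. \textbf{35} (1992).

\bibitem{Z04} S. Zelditch, \emph{The inverse spectral problem}, Surveys in Differential Geometry IX, International Press, 2004.

\end{thebibliography}

\end{document}
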